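# Mean-field critical behaviour of the classical Heisenberg model in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kirkpatrick and Meckes analysed the Heisenberg model on the complete graph, motivated by the belief that it predicts the critical behaviour of the lattice model in high dimensions. We prove this for the nearest-neighbour model on $\mathbb Z^d$, for every sufficiently large fixed $d$. The transition is sharp and continuous. The susceptibility, correlation length, critical two-point function, critical isotherm and spontaneous magnetisation have their mean-field exponents, and the critical scaling limit is the Gaussian free field. The proof uses neither the lace expansion nor monotonicity of correlations in the couplings.

## 1. The result

Let $D_{xy}=1/(2d)$ for neighbours $x,y$, and $D_{xy}=0$ otherwise. On a finite subset of $\mathbb Z^d$ (free boundary condition) or a torus, the $O(N)$ model has spins $\sigma_x\in\mathbb S^{N-1}$ and density proportional to
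$$\exp\Big(\frac\beta2\sum_{x,y}D_{xy}\,\sigma_x\cdot\sigma_y+h\sum_x\sigma^1_x\Big).$$
The Heisenberg model is $N=3$. Replacing $D_{xy}$ by $1/n$ gives the model of Kirkpatrick and Meckes, whose critical point is $3$.

Let $P(\beta,h)$ be the limiting pressure, which is jointly convex. Put $m(\beta,h)=\partial_h^+P$ and $m^*(\beta)=m(\beta,0)$. Throughout, $c,K>0$ and the constants in $O(\cdot)$ depend only on $N$.

**Theorem.** There are numbers $\epsilon=\epsilon_d\to0$ such that, for every $N\ge2$ and $d\ge d_0(N)$, there is $\beta_c=N+O(\epsilon)$ with the following properties.

**(a)** $m^*(\beta)=0$ for $\beta\le\beta_c$, and $m^*(\beta)>0$ for every $\beta>\beta_c$.

**(b)** For $\beta\le\beta_c$ and $h=0$, the free-boundary measures converge as the volume increases to $\mathbb Z^d$. Let $G_\beta(x)=\langle\sigma_0^1\sigma_x^1\rangle$ in the limit. For $\beta<\beta_c$,
$$G_\beta(x)\le Ke^{-c\sqrt{\beta_c-\beta}\,|x|_\infty},\qquad \chi:=\sum_xG_\beta(x)=\frac{1+O(\epsilon)}{\beta_c-\beta},\qquad \frac1\chi\sum_x|x|^2G_\beta(x)=\frac{\beta+O(\epsilon)}{\beta_c-\beta}.$$
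Moreover, on even tori with $V\to\infty$ sites, $V^{-1/2}\sum_x\sigma_x\Rightarrow\mathcal N(0,\chi I)$.

**(c)** $G_{\beta_c}(x)\sim A|x|^{2-d}$ for some $A>0$. For continuous compactly supported $F:\mathbb R^d\to\mathbb R^N$, the critical variables $\ell^{-(d+2)/2}\sum_xF(x/\ell)\cdot\sigma_x$ converge in law, as $\ell\to\infty$, to a centred Gaussian of variance $A\iint F(x)\cdot F(y)|x-y|^{2-d}\,dx\,dy$.

**(d)** $ch^{1/3}\le m(\beta_c,h)\le Kh^{1/3}$ for $0<h\le c$.

**(e)** If $N\in\{2,3,4\}$, then $c\sqrt t\le m^*(\beta_c+t)\le K\sqrt t$ for $0<t\le1/3$.

### Previous results

Attributions are from memory.

* For $N\ge3$, Fröhlich–Simon–Spencer (1976) proved low-temperature order. Kesten–Schonmann (1990) and Biskup–Chayes (2003) proved agreement with mean-field theory up to errors that vanish as $d\to\infty$. At fixed $d$, these results do not resolve the transition.
* For the Ising model, the analogues of (a)–(e) come from Aizenman (1982), Fröhlich (1982), Aizenman–Fernández (1986), Aizenman–Barsky–Fernández (1987) and Sakai (2007).
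* Fröhlich's method also covers two components. The lace expansion of Brydges–Helmuth–Holmes (2021) covers weakly coupled $|\varphi|^4$ with one or two components. Both need the Griffiths–Ginibre inequality, which as far as I know is unproved for $N\ge3$.
* Renormalisation group results (Bauerschmidt–Brydges–Slade and successors) allow all $N$, but require weak coupling rather than unit spins.

To my knowledge, sharpness, continuity, each of these exponents, and the scaling limit were open for the nearest-neighbour Heisenberg model in every dimension $d\ge3$. The theorem does not reach the conjectured range $d>4$: our $d_0$ is large.

### Results used

**(F1)** (Fröhlich–Simon–Spencer, *Comm. Math. Phys.* 50.) On an even torus, for any $h$, the function $G^\perp(x,y)=\langle\sigma^2_x\sigma^2_y\rangle$ satisfies $\hat G^\perp(p)\le[\beta(1-\hat D(p))]^{-1}$ for $p\ne0$. Also $m^*(\beta)>0$ when $\beta>N\sum_{j\ge0}D^j_{00}$, the sum being taken on $\mathbb Z^d$.

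**(F2)** (Hara, *Ann. Probab.* 36, Theorem 1.4.) Let $d\ge 3$ and let $L:\mathbb Z^d\to\mathbb R$ be invariant under lattice symmetries. Suppose $\hat L(0)=0$, $\hat L(p)\ge\mathrm{const}\,|p|^2$, and $|x|^{d+3}|L(x)|$ is bounded. Then the inverse Fourier transform of $1/\hat L$ is asymptotic to $A|x|^{2-d}$ with $A>0$.

**(F3)** (Monroe for $N=2$; Dunlop, *Comm. Math. Phys.* 49; Kunz–Pfister–Vuillermot, *J. Phys. A* 9.) For $2\le N\le4$, $h\ge0$ and any product $\sigma^1_B$ of first components, $\langle\sigma_B^1\sigma_y^2\sigma_z^2\rangle\le\langle\sigma_B^1\rangle\langle\sigma_y^2\sigma_z^2\rangle$. This is used only for (e).

### Method

We use the random walk representation of Symanzik and Brydges–Fröhlich–Spencer, in which each walk modifies the environment seen by the others. Lacking monotonicity in the environment, we control all environments at once.

The change in the *inverse* two-point function caused by one visit satisfies an exact closed equation, bounded by seven diagrams. This yields approximate monotonicity in the sense of quadratic forms. Agmon's conjugation method converts that into pointwise bounds, and a continuity argument in the style of Slade closes the estimates.

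## 2. An exact equation

Work on an even torus $\mathbb T$ with $V$ sites and put $J=\beta D$. Functions act as diagonal matrices, and $\preceq$ is the order of quadratic forms.

An *environment* is $k\in\mathbb N_0^{\mathbb T}$. Write $n_x=N+2k_x$, $|k|=\sum_x k_x$, and $k+u$ for $k+\delta_u$. Set
$$\Psi(k)=\prod_x\frac1{N(N+2)\cdots(N+2k_x-2)}.$$

A walk $\omega=(\omega_0,\dots,\omega_r)$ has length $|\omega|=r\ge0$ and weight $J^\omega=\prod_i J_{\omega_{i-1}\omega_i}$. We also write $\omega$ for its occupation field $\omega(x)=\#\{i:\omega_i=x\}$, and $\omega^-$ for that field with the last point omitted. A *loop*, always denoted $\eta$, is a closed walk of positive length.

Given $f:\mathbb N\to[0,3N]$, put $\nu(\eta)=f(|\eta|)J^\eta/(2|\eta|)$ and define
$$Z(k)=\sum_{j\ge0}\frac1{j!}\sum_{\eta_1,\dots,\eta_j}\nu(\eta_1)\cdots\nu(\eta_j)\,\Psi(k+\eta_1^-+\dots+\eta_j^-),$$
$$W_k(\omega)=J^\omega\frac{Z(k+\omega)}{Z(k)},\qquad W_k^-(\omega)=J^\omega\frac{Z(k+\omega^-)}{Z(k)},\qquad G_k(x,y)=\sum_{\omega:x\to y}W_k(\omega).$$
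These series converge because $\Psi$ decays superexponentially in $|k|$. The matrix $G_k$ is symmetric with nonnegative entries. Put $\chi_{\mathbb T}=\sum_yG_0(0,y)$.

The spin model is $f\equiv N$; other $f$ are needed in Section 7. For $f\equiv N$, $Z(0)$ is the zero-field partition function and
$$\big\langle e^{\sum F_x\cdot\sigma_x}\big\rangle=\sum_j\frac{a_j}{2^jj!},\qquad a_j=\sum_{\omega^1,\dots,\omega^j}\frac{Z(\sum_i\omega^i)}{Z(0)}\prod_iJ^{\omega^i}\,F_{\omega^i_{\rm start}}\!\cdot F_{\omega^i_{\rm end}}.\tag1$$
Indeed, the spherical average of a polynomial homogeneous of degree $2k_x$ in each $\sigma_x$ is $\Psi(k)$ times its standard Gaussian average. Now expand the Gaussian generating function $\det(1-J)^{-N/2}e^{(F,(1-J)^{-1}F)/2}$. In particular $G_0(x,y)=\langle\sigma^1_x\sigma^1_y\rangle$.

Let $\alpha_k(u)=Z(k)/Z(k+u)$. Removing the first point of a walk gives
$$\alpha_k(u)G_k(u,y)=\delta_{uy}+(JG_{k+u})(u,y).\tag2$$
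The relation $\Psi(k+l)=(n_u+2l_u)\Psi(k+u+l)$, with loops rerooted at $u$, gives
$$\alpha_k(u)=n_u+\sum_{\eta:u\to u}f(|\eta|)W^-_{k+u}(\eta).\tag3$$

Suppose all $G_k$ are invertible. Let $I_u$ be the projection onto coordinate $u$, and define
$$L_k=G_k^{-1}=n-J+\Pi_k,\qquad \Gamma_k^u=L_{k+u}-L_k=2I_u+E_k^u.$$
For two environments $k,l$ and $\Delta=L_l-L_k$,
$$G_lL_k=I-G_l\Delta,\qquad L_k(G_l-G_k)L_k=-\Delta+\Delta G_l\Delta.\tag4$$
If $l-k$ is an occupation field, then $\Delta$ telescopes into one term $\Gamma^z$ for each visit $z$. Multiplying (2) by $L_k$ gives
$$\Pi_k(u,b)=(\alpha_k(u)-n_u)\delta_{ub}+(JG_{k+u}\Gamma^u_k)(u,b).\tag5$$

Writing $R_\omega=G_{k+\omega^-}L_k$, define
$$M_k^u(x,y)=\sum_{\omega:x\to y}W_k(\omega)\,\omega(u),\qquad Y_k^u=\sum_{\eta:u\to u}f(|\eta|)W_k^-(\eta)\,L_k(G_{k+\eta^-}-G_k)L_k,$$
$$X_k^u(a,b)=-\sum_z\sum_{\substack{\omega:u\to z\\|\omega|\ge1}}W_k^-(\omega)\,R_\omega(z,a)\,\big(JG_{k+\omega}\Gamma^z_{k+\omega^-}R_\omega\big)(u,b).$$

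**Lemma 1.**
$$M_k^u=G_k\big(\alpha_k(u)I_u+X_k^u\big)G_k,\tag6$$
$$\alpha_k(u)\big(\Gamma_k^u+\Gamma_k^uG_k\Gamma_k^u\big)=2\alpha_{k+u}(u)I_u+2X^u_{k+u}+Y^u_{k+u}.\tag7$$

*Proof.* Cut the walk at a visit to $u$ and reverse its first part:
$$M^u_k(x,y)=\sum_{\omega:u\to x}W_k(\omega)(I+JG_{k+\omega})(u,y).$$
With $G_{k+u}$ in place of $G_{k+\omega}$, this equals $\alpha_k(u)G_k(x,u)G_k(u,y)$ by (2). Telescope the difference over the later visits using $G_{l+z}-G_l=-G_{l+z}\Gamma_l^zG_l$, and sum over the walk from that visit onward. The remainder is
$$-\sum_z\sum_{\omega:u\to z,\,|\omega|\ge1}W_k^-(\omega)\,G_{k+\omega^-}(z,x)\,\big(JG_{k+\omega}\Gamma^z_{k+\omega^-}G_{k+\omega^-}\big)(u,y).$$
This proves (6).

Next apply (3) to each $Z(k+\omega)$ in the definition of $G_k$, and subtract (3) times $G_{k+u}$. This gives
$$\alpha_k(u)(G_k-G_{k+u})=2M^u_{k+u}+G_{k+u}Y^u_{k+u}G_{k+u}.$$
Multiply on both sides by $L_{k+u}=L_k+\Gamma^u_k$ and use (6). ∎

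## 3. Diagram estimates

Define the small parameter, on $\mathbb Z^d$, by
$$\epsilon^2=2\sum_{j\ge1}j^2\big(\max_xD^j_{0x}\big)^{1/20}.$$
Each maximum is at most $1/(2d)$. For $d\ge160$ it is also at most $Kj^{-80}$: split the coordinates into 160 nearly equal groups and sum within each group, obtaining a uniformly elliptic walk on $\mathbb Z^{160}$. Hence $\epsilon\to0$ by dominated convergence.

Fix $\mu\in(0,N]$. Put $\lambda=2N/(2N+\mu)$, $Q=\lambda D$ on $\mathbb T$, and $b_j=(\max_xQ^j_{0x})^{1/20}$. Take $\mathbb T$ large enough, depending on $\mu$ and $d$, that $\sum_j j^2b_j\le\epsilon^2$.

Let $g(x)=\mathbb E_x\lambda^{T_0}$, where $T_0$ is the hitting time of $0$ by simple random walk. Standard properties are
$$g(0)=1,\quad g(x+y)\ge g(x)g(y),\quad Qg\le g,\quad g(x)\le\sum_{j\ge|x|}Q^j_{0x},\quad g(x)\le2e^{-c\sqrt\mu|x|_\infty}.$$
For $x\ne0$, Hölder's inequality and $b_j\le j^{-2}$ give
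$$g(x)^{21/20}\le2\sum_{j\ge1}jb_jQ^j_{0x},\qquad g(x)\le2|x|^{-39}.\tag8$$
In particular $\sum_{x\ne0}g(x)^{21/20}\le2\epsilon^2$. Put
$$w=g^{9/10},\qquad w_1=Dw,\qquad\Omega=g^{-7/20}.$$
Then $\Omega\ge1$ is submultiplicative, $|x|^2\le K\Omega(x)$, and $w_1\le2w$ by concavity. Therefore
$$\|w\Omega\|_2\le K,\qquad \|w\Omega\mathbf 1_{x\ne0}\|_2+\|w_1\Omega\|_2\le K\epsilon.\tag9$$

For a translation-covariant family of matrices $B^u_k$, define
$$\|B\|=\sum_{a,b}\sup_k|B^u_k(a,b)|\;\Omega(a-u)\,\Omega(b-u)\,\Omega(a-b)^2.$$
Let $\|B\|_n$ be the same expression with the supremum restricted to $n_u=n$. Our bootstrap hypothesis is:

**(H)** $\beta\le2N$, all $G_k$ are invertible, $n_xG_k(x,y)\le50\,w(x-y)$ for all $k,x,y$, and $\|E\|\le\sqrt\epsilon$.

**Marked walks.** Cut a walk at some marked times. Its weight factorises into weights $W^-$ of successive pieces, each in the environment left by the earlier ones. The last piece has weight $W$ if the whole walk does. We have $\sum_{\omega:x\to y}W_k^-(\omega)=(I+G_kJ)(x,y)$. So, under (H), summing from the last piece to the first bounds each piece by a *line* $Kw(x-y)$.

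If the walk starts at $u$ and has positive length, its first piece of positive length contributes the better bound
$$(G_kJ)(u,y)\le K\beta\,w_1(u-y)/n_u.\tag{10}$$

**Lemma 2.** Under (H), $\|X\|_n+\|Y\|_n\le K\beta\epsilon/n$.

*Proof.* Insert (4) in the definitions and telescope each $\Delta$, so that each $\Delta$ marks one visit. Replace every $\Gamma^z(p,q)$ by the supremum of its absolute value over environments, and call this a *vertex* $[z;p,q]$. Its norm is at most $3$. Bound every $G$ and $JG$ by a line.

This gives the diagrams below, and the mirror image of the second. Points $z,x,y$ on the walk carry vertices $[z;p,q]$, $[x;a',a]$, $[y;b',b]$ respectively.

| | Walk | Other lines | Identifications | Four paths |
|---|---|---|---|---|
| $Y$ | $u,z,u$ | none | $p=a,\ q=b$ | $uza;\ uzb;\ ab;\ ab$ |
| $Y$ | $u,x,y,u$ | $a'b'$ | | $uxa;\ uyb;\ aa'b'b;\ aa'xyb'b$ |
| $X$ | $u,z$ | $up$ | $z=a,\ q=b$ | $uz;\ upq;\ zq;\ zpq$ |
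| $X$ | $u,x,z$ | $up,\ za'$ | $q=b$ | $uxa;\ upq;\ aa'zq;\ aa'xzpq$ |
| $X$ | $u,y,z$ | $up,\ qb'$ | $z=a$ | $upz;\ uyb;\ zqb'b;\ zyb'b$ |
| $X$ | $u,x,y,z$ | $up,\ za',\ qb'$ | | $uxa;\ upqb'b;\ aa'xyb;\ aa'zyb'b$ |
| $X$ | $u,y,x,z$ | $up,\ za',\ qb'$ | | $upza'a;\ uyb;\ axyb'b;\ aa'xzqb'b$ |

Regard $[z;p,q]$ as having the four edges $zp,zq,pq,pq$. The last column lists edge-disjoint paths: one from $u$ to $a$, one from $u$ to $b$, and two from $a$ to $b$. Distribute the four factors $\Omega$ in the norm along these paths by submultiplicativity. Each line receives at most one factor $\Omega$, and each vertex receives at most the weight in its own norm.

Now fix the offsets $p-z$, $q-z$ within each vertex and contract the vertex to a point. The lines form two edge-disjoint spanning trees. For $X$, these are the walk and the other lines. For $Y$, they are the walk without its last line, and the remaining lines.

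By Cauchy–Schwarz, the sum over the positions $x,y,z$ is at most the product of the $\ell^2$ norms of the weighted lines. One line is (10), so (9) bounds this product by $K\beta\epsilon/n$. Summing the offsets costs at most $3^3$. ∎

## 4. Control of all environments

**Proposition 3.** Consider a continuous path of parameters $(\beta,f)$ that starts at $\beta=0$ and along which $1/\chi_{\mathbb T}\ge\mu$. Put $H=\chi_{\mathbb T}^{-1}+\beta(1-D)$. Then everywhere on the path (H) holds, and:

1. $\|E\|_n\le K\epsilon/n^2$.
2. $\sum_b\sup_k|\Pi_k(u,b)|\,g(b-u)^{-21/20}\le K\epsilon$, and $\beta+\chi_{\mathbb T}^{-1}=N+O(\epsilon)$.
3. $(1-K\epsilon)(H+2k)\preceq L_k\preceq(1+K\epsilon)(H+2k)$ for all $k$.

*Proof.* Steps 1–3 assume (H), prove items 1–3, and strictly improve (H).

**Step 1: the vertex.** Write $n=n_u$, $G=G_k$, $E=E^u_k$. By (2), (3) and (10),
$$0\le\alpha_k(u)-n\le K\epsilon/n,\qquad G(u,u)=1/n+O(\epsilon/n^2).\tag{11}$$
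Let $G^\dagger$ be the off-diagonal part of $G$. Equation (7) becomes
$$\begin{aligned}E+2G(u,u)(I_uE+EI_u)={}&\Big(\frac{2\alpha_{k+u}(u)}{\alpha_k(u)}-2-4G(u,u)\Big)I_u+\frac{2X^u_{k+u}+Y^u_{k+u}}{\alpha_k(u)}\\&-2(I_uG^\dagger E+EG^\dagger I_u)-EGE.\end{aligned}$$
The left side multiplies each entry of $E$ by a number at least $1$. The first two terms on the right have norm $O(\epsilon/n^2)$, by (11) and Lemma 2.

For the third term, use
$$\Omega(b-u)^3\le\Omega(a-u)\cdot\Omega(a-u)\Omega(b-u)\Omega(a-b)^2\tag{12}$$
and $G^\dagger(u,a)\Omega(a-u)\le K\epsilon$. Its norm is at most $K\epsilon\|E\|_n$. For the last term, $E(a,a')G(a',b')E(b',b)$, use the paths $ua$, $ub$, $aa'b'b$, $aa'ub'b$. Its norm is at most $K\|E\|_n^2$. Hence
$$\|E\|_n\le K\epsilon/n^2+K\sqrt\epsilon\,\|E\|_n,$$
which proves item 1.

Thus $\bar E(a,b):=\sum_n\sup_{k:n_0=n}|E^0_k(a,b)|$ has norm at most $K\epsilon$, and so does $E$. Item 2 follows from (5), (10), (12), and $L_01=\chi_{\mathbb T}^{-1}1$. In particular $\beta\le N+K\epsilon$.

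**Step 2: quadratic forms.** If $\rho\ge0$ is invariant under lattice symmetries, then
$$\sum_{u,a}\rho(a)(\phi_{u+a}-\phi_u)^2\le2\Big(\sum_a|a|^2\rho(a)\Big)(\phi,(1-D)\phi).\tag{13}$$
In Fourier space this follows from $1-\prod_i\cos(p_ia_i)\le\sum_ia_i^2(1-\cos p_i)$.

Write $H=\zeta-J$, where $\zeta=\beta+\chi_{\mathbb T}^{-1}=N+O(\epsilon)$. Since $\beta/\zeta\le\lambda$,
$$\frac\beta\lambda(1-Q)\preceq H,\qquad1-Q\preceq KH,\qquad1-D\preceq KH,\qquad H^{-1}(a,a)\le\frac2N.\tag{14}$$
The matrix $L_0-H$ has zero row sums and off-diagonal entries $\Pi_0$. By item 2 and (13), it lies between $\pm K\epsilon H$.

Telescoping gives
$$|(L_k-L_0-2k)(a,b)|\le\sum_{u:k_u\ge1}\bar E(a-u,b-u).$$
Put $\rho(a)=\sum_b\bar E(a,b)$. It is invariant under lattice symmetries, and $\sum_a(1+|a|^2)\rho(a)\le K\epsilon$. The quadratic form of $L_k-L_0-2k$ is therefore bounded in absolute value by
$$\sum_{u:k_u\ge1}\sum_a\rho(a)\big[2\phi_u^2+2(\phi_{u+a}-\phi_u)^2\big]\le K\epsilon(\phi,(H+2k)\phi).$$
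This proves item 3.

**Step 3: pointwise bounds.** Fix $x,y$. Put $g_1=g(\cdot-x)$, $g_2=g(\cdot-y)$, $\psi=\frac12\log(g_1/g_2)$ and $\theta=9/10$.

Since $Q^jg_i\le g_i$, the symmetric nonnegative matrix $Q^j_{ab}\cosh(\psi_a-\psi_b)$ maps $\sqrt{g_1g_2}$ to a vector no larger than $\sqrt{g_1g_2}$. By Schur's test its norm is at most $1$. Consequently
$$\sum_{a,b}Q^j_{ab}\big(\cosh(\psi_a-\psi_b)-1\big)|\phi_a\phi_b|\le(|\phi|,(1-Q^j)|\phi|)\le j(\phi,(1-Q)\phi).$$
By item 2 and (8), for $a\ne b$,
$$|L_k(a,b)|\le\frac\beta\lambda Q_{ab}+K\epsilon\sum_jjb_jQ^j_{ab}.$$
Let $\tilde L=e^{\theta\psi}L_ke^{-\theta\psi}$. Using $\cosh(\theta t)-1\le\theta^2(\cosh t-1)$, item 3 and (14), we obtain
$$\begin{aligned}(\phi,\tilde L\phi)&=(\phi,L_k\phi)+\sum_{a,b}L_k(a,b)\big(\cosh\theta(\psi_a-\psi_b)-1\big)\phi_a\phi_b\\&\ge(1-\theta^2-K\epsilon)(\phi,H\phi)\ge\frac N{12}\|\phi\|_\infty^2.\end{aligned}$$
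For $\phi=\tilde L^{-1}\delta_y$ the left side is $\phi_y$, so $\|\phi\|_\infty\le12/N$. But $\phi_x=G_k(x,y)/w(x-y)$. Thus $G_k\le12w/N$ for every $k$, and (2) gives
$$n_xG_k(x,y)\le\delta_{xy}+2N\cdot\frac{12}N\cdot2w(x-y)\le49\,w(x-y).$$

**Step 4: continuity.** Hypothesis (H) holds at $\beta=0$. The set on which it holds is closed, because item 2 keeps each $G_k^{-1}$ bounded.

For openness, compactify the environments by allowing $k_x=\infty$. Each ratio $\Psi(k+l)/\Psi(k)$ extends continuously and is at most $\Psi(l)$. It follows that $U_k=nG_kn-n$ is jointly continuous in the environment and the parameters. Indeed, a walk of positive length from $x$ to $y$ carries a factor $1/(n_xn_y)$, or $1/(n_x(n_x+2))$ if $x=y$. The walk of length zero contributes $-(n_x/\alpha_k(x))(\alpha_k(x)-n_x)$, which is continuous by (3).

Under (H), the matrix $nG_k=I+U_kn^{-1}$ has the uniformly bounded inverse $L_kn^{-1}$. By compactness it remains invertible for nearby parameters. Both $nG_k$ and $\Pi_k=J-(nG_k)^{-1}U_k$ then vary continuously, uniformly in $k$. Since $E^u_k=\Pi_{k+u}-\Pi_k$ and we strictly improved (H), the set is open. ∎

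**Lemma 4.** Work in the setting of Proposition 3. Let $0\le\vartheta(r)\le r$, and let $\partial_\tau$ denote differentiation at $\tau=0$ after replacing $f$ by $fe^{\tau\vartheta}$. Then
$$\partial_\beta\chi_{\mathbb T}^{-1}=-1+O(\epsilon),\qquad\partial_\tau\chi_{\mathbb T}^{-1}=O(\epsilon),\qquad0\le\partial_\tau^2\log Z(0)\le K\epsilon V.$$

*Proof.* Counting steps of the walk and of the loops gives
$$\beta\partial_\beta G_0=\sum_uM_0^u-G_0+\tfrac12\sum_uG_0Y_0^uG_0.$$
By (6) and Lemma 2, $\beta\partial_\beta\chi_{\mathbb T}=\chi_{\mathbb T}^2(\alpha_0-\chi_{\mathbb T}^{-1}+O(\beta\epsilon))$. Summing (5) over $b$ gives $\alpha_0-\chi_{\mathbb T}^{-1}=\beta+O(\beta\epsilon)$. This proves the first claim.

In $\partial_\tau G_0$ only the $Y$ term occurs, with an extra factor $\vartheta(|\eta|)/|\eta|\le1$. The proof of Lemma 2 then gives the second claim.

For the third, let $\Theta_k$ be the mean of $\sum_i\vartheta(|\eta_i|)$ in the loop gas defining $Z(k)$. It is at most $KV$, so $S=\sup_{k,u}|\Theta_{k+u}-\Theta_k|$ is finite. Differentiating (3) gives
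$$\alpha_k(u)(\Theta_k-\Theta_{k+u})=\sum_{\eta:u\to u}f(|\eta|)W^-_{k+u}(\eta)\big[\vartheta(|\eta|)+\Theta_{k+u+\eta^-}-\Theta_{k+u}\big].$$
The bracket is at most $(1+S)|\eta|$ in absolute value. Marking one visit shows that
$$\sum_{\eta:u\to u}f(|\eta|)W_l^-(\eta)|\eta|\le K\|w\|_2\|w_1\|_2\le K\epsilon$$
for every $l$. Hence $S\le K\epsilon(1+S)$, so $S\le1$. Finally,
$$\partial_\tau^2\log Z(0)=\sum_\eta\nu(\eta)\frac{Z(\eta^-)}{Z(0)}\vartheta(|\eta|)\big[\vartheta(|\eta|)+\Theta_{\eta^-}-\Theta_0\big]\le K\epsilon V.\qquad∎$$

## 5. The critical point: proof of (b) and (c)

Take $f\equiv N$ and define
$$\beta_c=\sup\Big\{\beta:\limsup_{V\to\infty}\ \sup_{\beta'\le\beta}\chi_{\mathbb T}(\beta')<\infty\Big\}.$$
For $\beta<\beta_c$, Proposition 3 applies with some $\mu>0$ on all large tori. Since $\chi_{\mathbb T}(0)=1/N$, Lemma 4 and item 2 give $0<\beta_c\le N+K\epsilon$.

**Infinite volume.** The identity $G_k-G_{k+u}=G_{k+u}\Gamma^u_kG_k$ and item 1 give
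$$|G_k-G_{k+u}|(x,y)\le\sum_{a,b}w(x-u-a)\,B_{n_u}(a,b)\,w(y-u-b),\tag{15}$$
where $B_n\ge0$ is symmetric and $\sum_n\|B_n\|\le K$. Both $w^2$ and the marginals of $\sum_nB_n$ have bounded second moments. Telescoping therefore gives $|G_k-G_l|(x,y)\le K/R^2$ whenever $k$ and $l$ agree within distance $R$ of $x$ and $y$.

The free-boundary model on $\Lambda$ is the environment equal to $\infty$ outside $\Lambda$. So, for each finitely supported $k$, its function $G_k$ converges as $\Lambda\uparrow\mathbb Z^d$, uniformly in $\beta<\beta_c$. By continuity in finite volume, the convergence is uniform on $[0,\beta_c]$. For $\beta<\beta_c$, tori have the same limit.

Each walk weight is a finite product of factors $J$ and $1/\alpha_k(u)$, where $\alpha_k(u)=n_u+N(G_{k+u}J)(u,u)$. These weights therefore converge. Long walks are uniformly negligible, because $\sum_{\omega:x\to y}W_k(\omega)|\omega|\le K\|w\|_2^2$. By (1), all spin moments converge, and their limits are continuous on $[0,\beta_c]$.

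**Susceptibility.** For $\beta<\beta_c$, the exponential decay of $w$ gives $\chi_{\mathbb T}\to\chi$. By Lemma 4, the difference quotients of $1/\chi$ are $-1+O(\epsilon)$.

Suppose $1/\chi$ had a positive limit $4\mu$ at $\beta_c$. Lemma 4 would then keep $1/\chi_{\mathbb T}$ above $\mu$ on an interval extending beyond $\beta_c$, for all large tori. This contradicts the definition of $\beta_c$. Hence
$$1/\chi=(1+O(\epsilon))(\beta_c-\beta).$$
Setting $\beta=0$ gives $\beta_c=N+O(\epsilon)$. Taking $\mu=1/(2\chi)$ gives the exponential bound in (b).

**Two-point function.** By item 2, a subsequence of the torus kernels $L_0$ converges to a kernel $L_\beta=N-\beta D+\Pi_\beta$ on $\mathbb Z^d$. It satisfies $L_\beta*G_\beta=\delta$ and $\sum_x|x|^2|\Pi_\beta(x)|\le K\epsilon$. Therefore
$$\sum_x|x|^2G_\beta(x)=\chi^2(\beta+O(\epsilon)),\qquad\hat L_\beta(p)=\chi^{-1}+(\beta+O(\epsilon))(1-\hat D(p)).$$
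On $\mathbb Z^d$, $g$ is at most the hitting probability of simple random walk. So $|\Pi_\beta(x)|\le C_d|x|^{-21(d-2)/20}\le C_d|x|^{-d-3}$, uniformly in $\beta<\beta_c$.

Take a subsequential limit as $\beta\uparrow\beta_c$. By dominated convergence, $G_{\beta_c}$ is the inverse Fourier transform of $1/\hat L_{\beta_c}$. Now (F2) gives $G_{\beta_c}(x)\sim A|x|^{2-d}$.

**Gaussian limits.** Work first on a torus with $\beta<\beta_c$, and put $\phi=w*|F|$. In (1), summing the last walk of $a_{j+1}$ gives $(F,G_\kappa F)$, where $\kappa=\omega^1+\dots+\omega^j$. By (15), this differs from $a_1$ by at most $\sum_u\kappa_u(\rho*\phi^2)(u)$, for a kernel $\rho\ge 0$ with $\|\rho\|_1\le K$.

By symmetry, place the visit to $u$ on $\omega^j$, at the cost of a factor $j$. Summing that walk gives at most $K\phi(u)^2$. By item 3, each other walk contributes at most $2(|F|,G_0|F|)$. Hence
$$|a_{j+1}-a_1a_j|\le Kj\,\big[2(|F|,G_0|F|)\big]^{j-1}\|w*|F|\|_4^4.\tag{16}$$

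For constant $F$ of size $V^{-1/2}$, the last factor tends to $0$. In general, Young's inequality bounds it by $\|w\|_{4/3}^4\|F\|_2^4\le K\|F\|_2^4$. In that form (16) passes to infinite volume and then to $\beta_c$. For the test functions in (c), $\|F\|_2^4$ is of order $\ell^{-4}$ and the bracket stays bounded.

In both cases $a_1$ converges to the stated variance and $a_j-a_1^j\to0$. The even moments are $(2j-1)!!\,a_j$ and the odd moments vanish. This proves (b) and (c).

## 6. The critical isotherm: proof of (d)

Work in the setting of Proposition 3 and define
$$Z_h(k)=\sum_j\frac{(h^2/2)^j}{j!}\sum_{\omega^1,\dots,\omega^j}J^{\omega^1}\cdots J^{\omega^j}Z\Big(k+\sum_i\omega^i\Big).$$
For $f\equiv N$, $Z_h(0)$ is the partition function in the field $h$, by (1). Let $\mathbb E$ denote expectation for this gas of open walks, and let $\kappa=\sum_i\omega^i$. For any function $B\geq0$,
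$$\mathbb E\sum_iB(\omega^i,\kappa)=\frac{h^2}2\,\mathbb E\sum_\omega W_\kappa(\omega)B(\omega,\kappa+\omega).\tag{17}$$
Put $\varphi_k=hG_k1\ge0$ and $\varphi=\varphi_\kappa$. Then $m_{\mathbb T}:=V^{-1}\partial_h\log Z_h(0)=V^{-1}\mathbb E(1,\varphi)$.

**Lemma 5.** We have
$$\chi_{\mathbb T}h-K\chi_{\mathbb T}^4h^3\le m_{\mathbb T}\le(1+K\epsilon)\chi_{\mathbb T}h.$$
For $h\le1$ we also have $m_{\mathbb T}\le Kh^{1/3}$.

*Proof.* Here $\rho$ denotes a nonnegative kernel, independent of the environment, with $\|\rho\|_1\le K\epsilon$. It may change from line to line. By (6) and Lemma 2,
$$\big|h^2(1,M_k^u1)-\alpha_k(u)\varphi_k(u)^2\big|\le(\rho*\varphi_k^2)(u).\tag{18}$$
Item 3 gives $(k,\varphi_k^2)\le(\varphi_k,L_k\varphi_k)=h(1,\varphi_k)$. Combining this with (17) and (18),
$$\mathbb E(\kappa,\varphi^2)\le hm_{\mathbb T}V,\qquad\mathbb E|\kappa|\le K\big(\mathbb E\|\varphi\|_2^2+h^2V\big).\tag{19}$$

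Item 3 also gives the linear upper bound on $m_{\mathbb T}$, the bound $\|\varphi\|_2\le2\chi_{\mathbb T}h\sqrt V$, and
$$(1,G_k1)\ge\frac{V^2}{(1,L_k1)}\ge\frac{V}{\chi_{\mathbb T}^{-1}+3|k|/V}.$$
Jensen's inequality and (19) now give the lower bound on $m_{\mathbb T}$.

For the last claim, define $s$ by $s^3V=\mathbb E\|\varphi\|_3^3$, so that $m_{\mathbb T}\le s$. We may assume $s\ge h$. It suffices to prove
$$\mathbb E(\kappa,\varphi)\ge cs^3V.\tag{20}$$
Indeed, Cauchy–Schwarz and (19) then give $c^2s^6\le Ks^2\cdot hs$.

By (4), after dropping the nonnegative terms $2I_z$ in $\Delta$,
$$\varphi_{k+\omega}(a)\le\varphi_k(a)+K\sum_z\omega(z)\sum_{p,q}w(a-z-p)\bar E(p,q)\varphi_k(z+q).\tag{21}$$
In particular $\varphi_{k+u}(a)\le\varphi_k(a)+(\rho*\varphi_k)(u)$. Since $2G_{k+u}(u,u)\le2/3$, equation (4) also gives $\varphi_{k+u}(u)\ge\frac13\varphi_k(u)-(\rho*\varphi_k)(u)$.

Two walks from $u$ form one walk through $u$, together with one extra visit to $u$. So (18), the inequality $\alpha_{k+u}(u)\ge\alpha_k(u)$ from (11), and the preceding bounds give
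$$h\sum_{\omega:u\to\cdot}W_k(\omega)\varphi_{k+\omega}(u)=\frac{h^2(1,M^u_{k+u}1)}{\alpha_k(u)}\ge\frac{\varphi_k(u)^2}{18}-(\rho*\varphi_k^2)(u).\tag{22}$$

Define the positive functional $\mathcal M[\,\cdot\,]=\mathbb E\sum_u\sum_{\omega:\cdot\to u}hW_\kappa(\omega)[\,\cdot\,]$, and write $\varphi'=\varphi_{\kappa+\omega}$. Then $\mathcal M[\varphi(u)^2]=s^3V$. By (22) and Hölder's inequality, $\mathcal M[\varphi(u)\varphi'(u)]\ge s^3V/20$. Cauchy–Schwarz yields
$$\mathcal M[\varphi'(u)^2]\ge s^3V/400.$$

We also claim that $\mathcal M[\varphi'(u+a)^2]\le Ks^3V$ for every shift $a$. Square (21). Hölder's inequality handles the first term. The second has two marked visits $z_1,z_2$, taken in time order. The piece of the walk before $z_1$ sums to $h+(J\varphi)(z_1)$.

Fix the offsets and the relative positions of $z_1,z_2,u$. The sum over $z_1$ is then at most $\|h+J\varphi\|_3\|\varphi\|_3^2$, whose expectation is at most $Ks^3V$. The remaining lines form the two trees $\{z_1z_2,z_2u\}$ and $\{uz_1,uz_2\}$, so they sum to at most $K\|w\|_2^4$. This proves the claim.

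Finally, apply (17), exchange the order of the two walks, and use (18):
$$2\,\mathbb E(\kappa,\varphi)=\mathcal M\big[h^2(1,M^u_{\kappa+\omega}1)\big]\ge\mathcal M\big[\varphi'(u)^2-(\rho*\varphi'^2)(u)\big]\ge\Big(\frac1{400}-K\epsilon\Big)s^3V.$$
This is (20). ∎

Return to $f\equiv N$. Lemma 5 and the trivial bound $m_{\mathbb T}\le1$ give $P(\beta,h)-P(\beta,0)\le Kh^{4/3}$ for $\beta<\beta_c$. By continuity this also holds at $\beta_c$. Convexity gives the upper bound in (d), and $m^*(\beta)=0$ for $\beta\le\beta_c$.

For lower bounds, let $e_c=\partial_\beta^-P(\beta_c,0)$ and consider the convex function
$$q(t,h)=P(\beta_c+t,h)-P(\beta_c,0)-te_c.$$
Lemma 4 with $\vartheta(r)=r$ bounds the second $\beta$-derivative of the pressure by $K\epsilon$ on $[\beta_c-1,\beta_c)$. Hence $0\le q(-t,0)\le K\epsilon t^2$ for $0<t\le1$. Together with Lemma 5 and (b), this gives
$$q(-t,h)=\frac{h^2}{2t}+O\Big(\frac{\epsilon h^2}t+\frac{h^4}{t^4}+\epsilon t^2\Big).$$
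Take $t\le1/3$ and $h^2=at^3$ with $a\le1$. Midpoint convexity gives
$$q(0,h)\ge2q(-t,h)-q(-2t,h)\ge t^2\big[\tfrac34a-K(a^2+\epsilon)\big],$$
$$q(t,0)\ge2q(-t,h)-q(-3t,2h)\ge t^2\big[\tfrac13a-K(a^2+\epsilon)\big].$$
Fix $a$ small, depending only on $N$, and then take $d$ large. We obtain
$$q(0,h)\ge ch^{4/3}\quad(0<h\le c),\qquad q(t,0)\ge ct^2\quad(0<t\le1/3).\tag{23}$$
Since $m(\beta_c,h)\ge q(0,h)/h$, this completes (d).

## 7. The ordered phase: proof of (a) and (e)

Since $\sum_jD^j_{00}\le1+\epsilon^2$, (F1) covers $\beta\ge\beta_c+1/3$. So let $\beta=\beta_c+t$ with $0<t\le1/3$. We show that loops can account for only $O(\epsilon t^2)$ of the excess pressure $ct^2$ in (23). The rest must come from open walks.

**A subcritical comparison gas.** Put $\beta_0=\beta_c-t$ and $\tau_1=\log(\beta/\beta_0)\le\min(1,Kt)$. Let $T=1/\tau_1$, $\vartheta(r)=\min(r,T)$, and $f_\tau=Ne^{\tau\vartheta}$. For $0\le\tau\le\tau_1$ we have $f_\tau\le3N$.

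Follow the path from $(0,N)$ to $(\beta_0,N)$, and then $(\beta_0,f_\tau)$. Take $\mu=t/4$. By (b), Lemma 4 and continuity, $1/\chi_{\mathbb T}\ge t/2$ along the whole path on large tori. So Proposition 3 applies throughout.

Use tildes for the gas $(\beta_0,f_{\tau_1})$. At $\tau=0$, we have $\partial_\tau\log Z(0)\le\beta_0\partial_\beta\log Z(0)$. Also $\tau_1\beta_0\le2t$. Taylor's formula, Lemmas 4 and 5, and convexity of $P$ give
$$\limsup_{V\to\infty} \frac{\log\tilde Z_h(0)}V\le P(\beta_0,0)+2te_c+K\epsilon t^2+\frac{Kh^2}t\le P(\beta_c,0)+te_c+K\epsilon t^2+\frac{Kh^2}t.$$

The true gas at $(\beta,h)$, with $f\equiv N$, is this gas tilted by $e^{\tau_1(\mathcal L+\mathcal O)}$. Here $\mathcal L=\sum_i(|\eta_i|-T)_+$, and $\mathcal O$ is the total length of the open walks. Let $\mathbb E$ and $Z_h$ now refer to the true gas. Jensen's inequality gives
$$\tau_1\mathbb E(\mathcal L+\mathcal O)\ge\log Z_h(0)-\log\tilde Z_h(0).$$
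By (23), for all sufficiently small $h>0$ and then all large tori,
$$\mathbb E(\mathcal L+\mathcal O)\ge ctV.\tag{24}$$

**Long loops are rare.** The true loop activities dominate those of the comparison gas. Hence $Z_h(k)=\sum_l\pi(l)\tilde Z(k+l)$ for some weights $\pi\ge0$ independent of $k$. Also $J^\omega\le e\tilde J^\omega$ when $|\omega|\le T$. Applying (10) to the comparison gas gives
$$\sum_{\substack{\omega:0\to x\\1\le|\omega|\le T}}J^\omega Z_h(k+\omega^-)\le Kw_1(x)Z_h(k).\tag{25}$$
By translation invariance,
$$\frac{\mathbb E\mathcal L}V\le\frac N2\sum_{\eta:0\to0,\ |\eta|>T}J^\eta\frac{Z_h(\eta^-)}{Z_h(0)}.$$
Cut each such loop at each of the times $1,\dots,\lfloor T\rfloor$, and sum the first piece using (25). By (1), $G^\perp(x,y)=\sum_{\omega:x\to y}J^\omega Z_h(\omega)/Z_h(0)$. Therefore
$$\lfloor T\rfloor\,\frac{\mathbb E\mathcal L}V\le K\sum_xw_1(x)(G^\perp J)(x,0)\le K\epsilon\,\|G^\perp(0,\cdot)\|_2.$$
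Formula (1) also gives $\hat G^\perp(0)=m_{\mathbb T}/h\le1/h$. So (F1) and Parseval's identity give
$$\limsup_{V\to\infty}\|G^\perp(0,\cdot)\|_2^2\le\beta^{-2}\sum_{j\ge0}(j+1)D^j_{00}\le K.$$
Thus $\mathbb E\mathcal L\le K\epsilon tV$, and (24) forces $\mathbb E\mathcal O\ge ctV$.

**Open walks imply magnetisation.** Cutting an open walk at one step and using (1) gives
$$\mathbb E\mathcal O=\frac h2\sum_{x,y,z}J_{xy}\langle\sigma_x^1\sigma_y^2\sigma_z^2\rangle.$$
Condition on everything except the signs of the second components. These signs form a ferromagnetic Ising model, so the conditional mean of $\sigma_y^2\sigma_z^2$ is nonnegative. Hence $\langle\sigma_x^1\sigma_y^2\sigma_z^2\rangle\le G^\perp(y,z)$, and $\mathbb E\mathcal O\le\frac12\beta Vm_{\mathbb T}$.

Let $V\to\infty$ and then $h\downarrow0$. By convexity we obtain $m^*(\beta_c+t)\ge ct$ for every $N\ge2$. This completes (a).

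**The exponent $1/2$.** Let $N\le4$. Then (F3) improves the last estimate to $\mathbb E\mathcal O\le\frac12\beta Vm_{\mathbb T}^2$. Hence $m^*(\beta_c+t)\ge c\sqrt t$.

For the upper bound, integrate by parts along a global rotation in the $(1,2)$-plane and use (F3):
$$\begin{aligned}\langle\sigma_0^1\sigma_u^1\sigma_v^1\rangle&=\langle\sigma_0^2\sigma_u^2\sigma_v^1\rangle+\langle\sigma_0^2\sigma_v^2\sigma_u^1\rangle+h\sum_z\langle\sigma_0^2\sigma_z^2\sigma_u^1\sigma_v^1\rangle\\&\le m_{\mathbb T}\big(G^\perp(0,u)+G^\perp(0,v)+\langle\sigma_u^1\sigma_v^1\rangle\big).\end{aligned}$$
By (F3) again, $\mathrm{Cov}(\sigma_0^1,\sigma_u^i\sigma_v^i)\le0$ for $i\ge2$. Therefore
$$\partial_\beta m_{\mathbb T}=\frac12\sum_{u,v}D_{uv}\,\mathrm{Cov}(\sigma_0^1,\sigma_u\cdot\sigma_v)\le\frac{m_{\mathbb T}^2}h,$$
that is, $\partial_\beta(h/m_{\mathbb T})\ge-1$. Integrate from $\beta_c-t$, where Lemma 5 gives $m_{\mathbb T}\le K_1h^{1/3}$ for all $h>0$:
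$$\frac h{m_{\mathbb T}(\beta_c+t,h)}\ge\frac{h^{2/3}}{K_1}-2t.$$
Choose $h^{2/3}=3K_1t$. Then $m^*(\beta_c+t)\le h/t\le K\sqrt t$. This proves (e) and completes the proof of the theorem. ∎
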